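# The Williams Conjecture fails in every way that periodic points allow

Claude

*Autonomous unpublished manuscript*

**Abstract**

We show that the relative sign-gyration invariant takes all of its possible values in every shift equivalence class of mixing shifts of finite type, and we find all the groups of values which occur for a given entropy and given numbers of short orbits. Hence, at every positive entropy of a mixing shift of finite type, one shift equivalence class can hold arbitrarily many conjugacy classes.

## 1. Introduction

Williams [18] reduced conjugacy of shifts of finite type (SFTs) to strong shift equivalence of matrices, and conjectured that shift equivalence would serve as well. Kim and Roush refuted this, first for reducible matrices [8] and then for primitive ones [9]. Their primitive example is a pair of $7\times7$ matrices, separated by an invariant in $\mathbb Z/2$. Wagoner [17] obtained another such invariant from $K_2$. The recent preprint [6] proves that conjugacy of mixing SFTs is decidable. It also exhibits a shift equivalence class made of exactly three conjugacy classes, with $4\times4$ representatives, and shows that no primitive counterexample consists of two $3\times3$ matrices.

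Here we ask how large the failure can be. The orbit counts of a primitive matrix $A$ determine a finite abelian group $F(A)$, and the automorphisms of its dimension module determine a subgroup $K(A)$. The invariant of Kim and Roush lies in the quotient, whose order we call $\kappa(A)$. The Realization Theorem (Section 6) says that for every $A$ the invariant takes every value, so that the shift equivalence class of $A$ holds at least $\kappa(A)$ conjugacy classes. The Subgroup Theorem (Section 7) says that $K(A)$ can be any subgroup, even when the entropy and the numbers of short orbits are prescribed.

The counterexamples follow in Section 8. For every Perron number $\lambda>1$ and every $N\ge2$ there are $N$ shift equivalent, pairwise nonconjugate mixing SFTs of entropy $\log\lambda$ which have every least period except $N$. The class of one $3\times3$ zero-one matrix holds at least 24 conjugacy classes. Over $n\times n$ matrices, the maximum of $\kappa$ is $\exp(n^2\log n-\frac34n^2+O(n\log n))$. Finally, the exponents $k$ at which the invariant separates $k$th powers can follow any pattern which is not ruled out trivially. No machine computation is needed.

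The converse assertion, that equal invariants force conjugacy, is statement (C) of Section 4. We understand it to be the classification theorem behind [6], whose notation $F(A)$ and $\Omega$ we borrow. We have seen only part of that preprint, so none of our theorems depends on (C). Granting it, all of our counts are exact (Remark 1).

## 2. General background

Matrices have integer entries unless we say otherwise, and they act on row vectors. For a square matrix $A$, define integers $q_m(A)$ by
$$\det(I-tA)=\prod_{m\ge1}(1-t^m)^{q_m(A)},\qquad\text{that is,}\qquad \operatorname{tr}A^k=\sum_{m\mid k}m\,q_m(A).$$
If $A\ge0$, then $q_m(A)$ counts the orbits of length $m$ of the edge shift $\sigma_A$, and we call $m$ *missing* if $q_m(A)=0$. We do not count $(1)$ as primitive. Thus a primitive $A$ has spectral radius $\lambda_A>1$, and $q_m(A)\sim\lambda_A^m/m$. The number $\lambda_A$ is a Perron number: an algebraic integer which exceeds the moduli of its other conjugates.

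Put $\mathcal R=\mathbb Z[x,x^{-1}]$. The *dimension module* of an $n\times n$ matrix $A$ is $G_A=\mathcal R^n/\mathcal R^n(xI-A)$. It is the direct limit of $\mathbb Z^n$ under $A$, with $x$ acting as $A$. A *step* from $A$ to $B$ is a pair $(R,S)$ with $A=RS$ and $B=SR$. The matrix $R$ then induces an isomorphism $G_A\to G_B$. A *path* is a chain of steps, each taken in either direction, and it induces the composite isomorphism.

For primitive $A$, pairing with a positive right eigenvector gives a functional $G_A\to\mathbb R$. An isomorphism $h$ between the modules of primitive matrices preserves these functionals up to a scalar. We call $h$ *positive* if that scalar is positive. Exactly one of $\pm h$ is positive. An isomorphism induced by a nonnegative matrix, or by a path of nonnegative steps, is positive.

We use the following known results.

1. For $A,B\ge0$, the shifts $\sigma_A,\sigma_B$ are conjugate if and only if a path of nonnegative steps joins $A$ to $B$. Primitive matrices are shift equivalent if and only if their dimension modules are isomorphic ([18]; [12, Chapter 7]).

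2. Every isomorphism $G_A\to G_B$ is induced by a path. Two paths inducing the same isomorphism are homotopic in Wagoner's complex $RS(\mathbb Z)$, whose triangles have sides $(R_1,R_2S)$, $(R_2,SR_1)$, $(R_1R_2,S)$ ([15], [16]; see [9, Sections 2–4]).

3. Let $A$ be primitive, and let $C\ge0$ have no zero row or column. Suppose $C$ has spectral radius less than $\lambda_A$, and $q_m(C)\le q_m(A)$ for all $m$. Then $C$ is a principal submatrix of a primitive $A'$ with $\sigma_{A'}$ conjugate to $\sigma_A$. This is Krieger's Embedding Theorem [11] followed by Nasu's Masking Lemma [14]; see [12, Sections 10.1–10.2].

4. Let $p\in\mathbb Z[t]$ equal $\prod(1-t^m)^{q_m}$ with all $q_m\ge0$. Suppose $p$ has a simple root in $(0,1)$ which is smaller in modulus than its other roots. Then $p=\det(I-tA)$ for a primitive $A$ (Kim, Ormes and Roush [7]).

5. If a nonzero element of a number field is a $2n$th power modulo all but finitely many primes of degree one, then it is an $n$th power. (By Chebotarev's theorem the hypothesis extends to almost all primes, and the Grunwald–Wang theorem [1, Chapter X] applies.)

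## 3. Periodic points and sign-gyration numbers

Fix $M\ge2$, and put
$$L=(M!)^2,\qquad E=\prod_{m\le M}\mathbb Z/m .$$
Let $e_m$ generate the $m$th factor. A *basis* for the orbits of length $m$ of a shift is an ordered list of one point from each. Let $\phi$ be a shift-commuting bijection between the points of period at most $M$ of two shifts. For bases $(y_i)$, $(z_i)$ in length $m$, write $\phi(y_i)=\sigma^{n(i)}z_{\pi(i)}$. Let $\mathrm{GY}_m=\sum n(i)$, and let $\mathrm{OS}_m$ be the parity of $\pi$. The sign-gyration number [4] of $\phi$ is the element of $E$ with coordinates
$$\mathrm{GY}_m+\frac m2\sum_{j\ge1,\ 2^j\mid m}\mathrm{OS}_{m/2^j}.$$

As in [10], we make all choices lexicographically. Number the parallel edges of each graph. Order the edges by initial vertex, then terminal vertex, then number. Order the points $y$ of least period $m$ by their words $y_0\cdots y_{m-1}$. As a basis, take the least points of the orbits in increasing order.

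A nonnegative step $(R,S)$ from $A$ to $B$ defines a bipartite graph with $R$-edges $r$ and $S$-edges $s$. Order the walks $rs$ from $i$ to $j$ by middle vertex, then number of $r$, then number of $s$, and match them in order with the $A$-edges from $i$ to $j$. Match the walks $sr$ with the $B$-edges in the same way. Then $(r_is_i)_i\mapsto(s_ir_{i+1})_i$ is a conjugacy. Its sign-gyration number is denoted $\operatorname{sgc}(R,S)$.

LEMMA 3.1. (a) *The value $\operatorname{sgc}(R,S)$ depends only on $R$ and $S$ modulo $L$. It therefore extends to all steps, and it vanishes if $R\equiv0$ or $S\equiv0$.*

(b) *If $R$ and $S$ are compatibly block upper triangular, with diagonal blocks $R_1,R_2$ and $S_1,S_2$ (possibly empty), then $\operatorname{sgc}(R,S)=\operatorname{sgc}(R_1,S_1)+\operatorname{sgc}(R_2,S_2)$.*

(c) *Given two steps of the same shape, form the bipartite graph of the positions at which either is nonzero. If the steps agree at every position lying on a closed walk of length at most $2M$, then they have the same $\operatorname{sgc}$.*

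(d) *We have $\operatorname{sgc}(I,A)=0$ and $\operatorname{sgc}(A,I)=\sum_m q_m(A)e_m$.*

*Proof.* On both sides of a nonnegative step, the points of period at most $M$ correspond to closed walks of length at most $2M$ in the bipartite graph. Both orderings are determined by the vertices visited and by the relative order of the numbers on parallel edges. Call these data the pattern. The contribution of a walk to $\mathrm{GY}_m$ depends only on its pattern. The parity $\mathrm{OS}_i$, which is needed only for $i\le M/2$, counts the pairs of basis points whose order is reversed. Whether a pair counts depends only on its joint pattern.

The number of walks, or pairs, with a given pattern is a product of binomial coefficients $\binom za$, where $z$ is an entry of $R$ or $S$ and $a\le M$. Changing $z$ by $L$ changes $\binom za$ by a multiple of $L/a!$, and so by a multiple of $M!$. This gives (a).

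For the other parts, reduce all entries into $[0,L)$. In (b), each closed walk stays in one block, and the walks of the first block come first in both orderings. In (c), the two steps have the same short closed walks, ordered in the same ways. In (d), the two conjugacies are the identity and the shift, and by Möbius inversion $q_m(A)\bmod m$ depends only on $A\bmod m^2$. □

The function $\operatorname{sgc}$ vanishes around nonnegative triangles; this holds for any choice of bases and matchings [9, Section 5]. Every triangle is congruent modulo $L$ to a positive one, so $\operatorname{sgc}$ vanishes around all triangles. This is the Cocycle Lemma of [9], credited there to Boyle. By result 2, summing along a path now defines $\operatorname{sgc}(h)\in E$ for every isomorphism $h:G_A\to G_B$, and $\operatorname{sgc}$ is additive under composition. On automorphisms it does not depend on the matrix presenting the module.

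For a nilpotent matrix $C$, let $\nu(C)$ be the $\operatorname{sgc}$ of any path from $C$ to the matrix $(0)$.

LEMMA 3.2. *Let $J=\begin{pmatrix}A&Y\\0&C\end{pmatrix}$ with $C$ nilpotent. The isomorphism $G_J\to G_A$ given by projection has $\operatorname{sgc}$ equal to $\nu(C)$. If $A$ is also nilpotent, then $\nu(J)=\nu(A)+\nu(C)$.*

*Proof.* Choose $T$ invertible over $\mathbb Z$ with $T^{-1}CT$ strictly upper triangular. By 3.1(b) and (d), the step $(I\oplus T,(I\oplus T)^{-1}J)$ has the value $\operatorname{sgc}(T,T^{-1}C)$. Now delete the vertices of $C$ from last to first. Each deletion is a step $\left(\binom I0,(A'\ Y')\right)$, which has value zero by (b) and (d). The same argument without $A$ shows that $\nu(C)=\operatorname{sgc}(T,T^{-1}C)$. □

We also need an explicit path for an automorphism $u$. Dividing $\mathbb Z^n$ by the eventual kernel of $A$, we may assume that $A$ is nonsingular. Then $G_A=\bigcup_k\mathbb Z^nA^{-k}$, and $u$ is a rational matrix commuting with $A$. Suppose $u$ is integral, as it is after multiplication by a power of $x$. Consider lattices
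$$\mathbb Z^n=\Lambda_0\supset\Lambda_1\supset\dots\supset\Lambda_j=\mathbb Z^nu,\qquad \Lambda_iA\subset\Lambda_{i+1}.\tag{3.1}$$
One choice is $\Lambda_i=\mathbb Z^nu+\mathbb Z^nA^i$ with $j$ large. Give each lattice a basis, letting the basis of $\Lambda_j$ be the image under $u$ of the basis of $\Lambda_0$. Let $R_i$ be the matrix of the inclusion $\Lambda_{i+1}\to\Lambda_i$, and let $S_i$ be the matrix of $A:\Lambda_i\to\Lambda_{i+1}$. The steps $(R_i,S_i)$ form a closed path which induces $u$.

LEMMA 3.3. *Let $u$ be an automorphism of $G=G_A$. Let $V\subset G\otimes\mathbb Q$ be a subspace invariant under $x$ and $u$, and put $G'=G\cap V$. Then*
$$\operatorname{sgc}(u)=\operatorname{sgc}(u|G')+\operatorname{sgc}(u|G/G').$$

*Proof.* Both sides are additive in $u$, so we may assume $u$ is integral. In (3.1), choose each basis to end with a basis of $\Lambda_i\cap V$. The steps are then block upper triangular. Their diagonal blocks form paths which induce $u$ on $G/G'$ and on $G'$. Apply 3.1(b). □

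## 4. The obstruction

For $A\ge0$, let $H(A)\subset E$ be the group of sign-gyration numbers of shift-commuting permutations of the points of period at most $M$. These permutations are generated by rotations of one orbit and exchanges of two. So $H(A)$ is generated by the elements
$$e_m\quad(q_m(A)\ge1),\qquad\qquad \sum_{j\ge1,\ 2^jm\le M}2^{j-1}m\,e_{2^jm}\quad(q_m(A)\ge2).$$
A nonnegative step at $A$ has its $\operatorname{sgc}$ in $H(A)$, since its conjugacy becomes such a permutation when the two bases are identified.

Let $A$ be primitive, and take $M$ at least as large as every missing period. Put $F(A)=E/H(A)$. Enlarging $M$ only adds coordinates which are killed. The group $F(A)$ is nonzero exactly when some $m\ge3$ is missing, or when $q_2=0$ and $q_1\le1$.

For an isomorphism $h:G_B\to G_A$, let $\Omega(h)$ be the class of $\operatorname{sgc}(h)$ in $F(A)$. Define
$$K(A)=\{\Omega(u):u\text{ is a positive automorphism of }G_A\},\qquad \kappa(A)=[F(A):K(A)].$$
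If $B$ is primitive and shift equivalent to $A$, choose a positive $h:G_B\to G_A$ and set
$$\operatorname{rsgc}[B,A]=\Omega(h)+K(A)\ \in\ F(A)/K(A).$$
This does not depend on $h$. A path of nonnegative steps induces a positive isomorphism with $\Omega=0$. Hence $\operatorname{rsgc}[B,A]$ depends only on the conjugacy class of $\sigma_B$. This is the obstruction of [9], adapted to shifts which may have short orbits. The converse mentioned in the introduction is:

(C) *If $A$ and $B$ are shift equivalent primitive matrices with $\operatorname{rsgc}[B,A]=0$, then $\sigma_A$ and $\sigma_B$ are conjugate.*

## 5. Nilpotent matrices with a gyration

Let $W=I-\sum_{k=1}^dP_kt^k$ be an $r\times r$ matrix over $\mathbb Z[t]$. Here $d$ is a chosen bound for the degree. Put $\widetilde W=x^dW(1/x)$, and let $b_1,\dots,b_r$ be the standard basis vectors. The *companion* $W^\sharp$ is the matrix of $x$ on $\mathbb Z[x]^r/\mathbb Z[x]^r\widetilde W$ in the basis $x^ib_j$, $0\le i<d$. We index this basis by the pairs $(i,j)$ in lexicographic order, and call $i$ the *level*.

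The companion has the entry $1$ from $(i,j)$ to $(i+1,j)$, the entry $P_k(j,j')$ from $(d-1,j)$ to $(d-k,j')$, and zeros elsewhere. Its dimension module is $\mathcal R^r/\mathcal R^rW(1/x)$, and $\det(I-tW^\sharp)=\det W$. In particular $W^\sharp$ is nilpotent when $\det W=1$.

Let $\|W\|$ be the sum of the absolute values of all coefficients of $W$. Consider a family of $r\times r$ matrices $W_N$, defined for infinitely many $N$, each with a degree bound $d\ge N$. We call the family *thin* if
$$W_N\equiv I\pmod{t^N},\qquad \|W_N\|=N^{O(1)}.$$

GYRATION LEMMA 5.1. *For $2\le m\le M$ there is a thin family $Z_N$, $N>M$, with $\det Z_N=1$ and $\nu(Z_N^\sharp)=e_m$.*

*Proof.* Let $P$ be the permutation matrix of an $m$-cycle, and put
$$W_\infty=(I-tP)\oplus\big((1-t^m)^{-1}\big),\qquad \Theta=P\oplus(1).$$
These matrices commute. Elementary operations reduce $I-tP$ to $\operatorname{diag}(1,\dots,1,1-t^m)$. By Whitehead's lemma, $W_\infty$ is therefore a product of elementary matrices over $\mathbb Z[t,(1-t^m)^{-1}]$. Expand the entries of the factors as power series, and discard the terms of degree $N$ or more. The product becomes a matrix $W$ over $\mathbb Z[t]$ with $\det W=1$ and $W\equiv W_\infty\pmod{t^N}$. The coefficients of the series grow polynomially, so $\|W\|$ and $\|W^{-1}\|$ are $N^{O(1)}$. Put
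$$U=W^{-1},\qquad W'=\Theta W\Theta^{-1},\qquad Z_N=UW'.$$
Then $W'\equiv W\pmod{t^N}$, so $Z_N$ is thin. We use one degree bound $d\ge N$ for $U,W,W'$, and the bound $2d$ for products.

We first show that
$$\nu(W'^\sharp)-\nu(W^\sharp)=e_m.\tag{5.1}$$
Let $R$ act as $\Theta$ on each level. Then $(R,W^\sharp R^{-1})$ is a step from $W'^\sharp$ to $W^\sharp$. An entry coming from $P_k$ lowers the level by $k-1$, so a closed walk through it has length at least $2k$. By 3.1(c) and (a), we may therefore erase the $P_k$ with $k>M$ and reduce the rest into $[0,L)$.

This turns $W^\sharp$ into a nonnegative matrix which commutes with $R$, and whose graph has two disjoint parts. The first part carries a single orbit, of length $m$, and the conjugacy acts on it as the shift. On the second part the conjugacy is the identity. This proves (5.1).

Now let $V$ be $W$ or $W'$. The group $\mathbb Z[x]^r/\mathbb Z[x]^r\widetilde U\widetilde V$ has a second basis, consisting of the $x^ib_j$ followed by the $x^ib_j\widetilde V$, with $0\le i<d$. We give $x^ib_j\widetilde V$ the level $d+i$. In this basis $x$ has the matrix
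$$J_V=\begin{pmatrix}V^\sharp&*\\0&U^\sharp\end{pmatrix}.$$
Let $R_V$ be the unitriangular matrix expressing the second basis in terms of the first, and put $S_V=R_V^{-1}J_V$. Then $(R_V,S_V)$ is a step from $J_V$ to $(UV)^\sharp$. By Lemma 3.2,
$$\nu(V^\sharp)+\nu(U^\sharp)=\operatorname{sgc}(R_V,S_V)+\nu((UV)^\sharp).\tag{5.2}$$

Give the coefficients of $t^k$ in $U$ and $V$ the weight $k$. An entry of $R_V$ or $R_V^{-1}$ from level $a$ to level $b$ is a universal homogeneous polynomial of weight $a-b$ in these coefficients. For $J_V$ and $S_V$ the weight is $a-b+1$. Entries of negative weight are zero. Along a closed walk of length at most $2M$, the weights add up to at most $M$. So the entries on such a walk involve only coefficients of degree at most $M$, and these are the same for $W$ and $W'$.

By 3.1(c), $\operatorname{sgc}(R_V,S_V)$ is the same in both cases. Also $(UW)^\sharp=I^\sharp$ is strictly upper triangular, so $\nu((UW)^\sharp)=0$. Subtracting the two instances of (5.2) and using (5.1) gives $\nu(Z_N^\sharp)=e_m$. □

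## 6. Realizing the obstruction

The next lemma attaches a thin matrix to a primitive one by means of a double cover.

SURGERY LEMMA 6.1. *Let $A$ be primitive and let $W_N$ be a thin family. For all large $N$ the following hold, with $W=W_N$ and $C=W^\sharp$.*

(i) *Suppose $\det W$ and $\det(I-tA)$ have no common root, and let $0\to G_C\to G\to G_A\to0$ be any extension of $\mathcal R$-modules. Then $G\cong G_B$ for a primitive $B$ with $\lambda_B=\lambda_A$, with $q_m(B)=q_m(A)$ for $m<N$, and with $q_m(B)>0$ for $m\ge N$.*

(ii) *Suppose $\det W=1$. Then there are a primitive $B$ and a positive isomorphism $h:G_B\to G_A$ with $\operatorname{sgc}(h)\in\nu(C)+H(A)$.*

*Proof. Making room.* Let $|C|$ be the matrix of absolute values of $C$. Form $C'$ by adding to its graph three *extra* edges from $(d-1,j)$ to $(0,j)$, for each $j$. We call the vertices $(0,j)$ *entrances*. They generate the module $G_C$. Every vertex of $C'$ lies on a cycle.

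A periodic orbit of $C'$ breaks at level $d-1$ into excursions of length at least $N$, and there are at most $3\|W\|$ different excursions. Hence $q_m(C')=0$ for $m<N$, and $q_m(C')\le(3\|W\|+1)^{m/N}$ for all $m$. Fix $\mu$ with $1<\mu<\lambda_A$. For large $N>M$,
$$q_m(C')\le\mu^m<q_m(A)\qquad(m\ge N),$$
and so $C'$ and $C$ have spectral radius at most $\mu$.

Let $\Pi$ be a permutation matrix with $q_m(A)$ cycles of length $m$ for each $m<N$. By result 3 we may assume that $C'\oplus\Pi$ is a leading principal submatrix of $A$; the change of presentation affects neither conclusion. The cycles of $\Pi$ account for all the short orbits. Therefore:

$(*)$ No vertex of $C'$ lies on a closed walk of $A$ of length less than $N$.

Pad $C$ with zeros to the size $n$ of $A$. This does not change $G_C$, nor $\nu(C)$ in case (ii). Give each edge $e$ of $|C|$ the sign $c(e)=\pm1$ of its entry in $C$. Put $c(e)=0$ on all other edges of $A$, including the extra edges.

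*A double cover.* Fix $k\ge0$. To each walk $p$ of length $k+1$, with last edge $e$, assign $y(p)\in\{0,1\}$ as follows. If $c(e)=-1$, or if $e$ is a first extra edge, then $y(p)=1$. If $e$ is a third extra edge, then $y(p)$ may be chosen freely. In all other cases $y(p)=0$. The map $z\mapsto c(e)z+y(p)$ sends $\{0,1\}$ into itself.

Let $p^-$ and $p^+$ be the initial and final subwalks of $p$ of length $k$. Form a graph whose vertices are the pairs $[w,z]$, with $w$ a walk of length $k$ and $z\in\{0,1\}$. For each $p$ and $z$ it has an edge
$$[p^-,z]\longrightarrow[p^+,\,c(e)z+y(p)].$$
Let $\widehat B$ be its adjacency matrix. Choose a strongly connected component which no edge leaves, and let $B$ be its matrix. This component has a vertex over every $w$.

We claim that it contains every vertex $[w,z]$ at which a left-infinite walk ends. If that walk uses an edge with $c=0$, the end of the edge does not depend on the starting value of $z$, so it lies in the component. Otherwise $w$ is a walk in $|C|$, starting at some $(i,j)$. Precede $w$ by the walk from $(0,j)$ up to $(i,j)$, and precede that by the first or the second extra edge. These two edges produce both values of $z$, and the edges of $|C|$ act bijectively. So both $[w,0]$ and $[w,1]$ lie in the component.

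Thus $B$ is irreducible, and it is obtained from $\widehat B$ by repeatedly deleting vertices with no incoming edge. These deletions give a path of nonnegative steps from $B$ to $\widehat B$, which induces the inclusion of vertices.

In the basis made of the $[w,0]$ followed by the $[w,1]-[w,0]$, the matrix $\widehat B$ becomes
$$J=\begin{pmatrix}A_k&Y_k\\0&C_k\end{pmatrix},$$
where each $p$ contributes $1$, $y(p)$, $c(e)$ to the $(p^-,p^+)$ entries of $A_k$, $Y_k$, $C_k$ respectively. Let $T$ send a walk of length $k$ to its terminal vertex. Let $D$ send a vertex to the sum of the walks of length $k$ which start there. Then $AD=DA_k$ and $C_kT=TC$. Both induce isomorphisms of dimension modules: $DT=A^k$ and $TD=A_k^k$, while $T$ is onto and its kernel is killed by $C_k^k$. Applying $I\oplus T$ and $D\oplus I$, we find that $G_B$ is isomorphic to the module of
$$\begin{pmatrix}A&Y\\0&C\end{pmatrix},\qquad Y=DY_kT.\tag{6.1}$$
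The entry $Y(i,j)$ is the sum of $y(p)$ over the walks $p$ from $i$ to $j$.

By (6.1), $\lambda_A$ is a simple, strictly dominant eigenvalue of $B$. So $B$ is primitive. Each periodic orbit of $\sigma_A$ which is not contained in $|C|$ has exactly one lift, of the same length. Hence $q_m(B)=q_m(A)$ for $m<N$, and $q_m(B)\ge q_m(A)-q_m(C')>0$ for $m\ge N$.

*Proof of* (i). The presentation of $G_A$ gives
$$\operatorname{Ext}^1_{\mathcal R}(G_A,G_C)=G_C^{\,n}/(xI-A)G_C^{\,n},$$
and the class of (6.1) is represented by the $n$ rows of $Y$. This group is killed by the characteristic polynomials of $A$ and of $C$. They have no common nonzero root, so the group is killed by a positive integer $\Delta$, and it is finite.

Consider the classes of the matrices $Y'$ supported in the entrance columns. They form a subgroup, which is stable under $x$ because $xY'$ and $AY'$ have the same class. Being finite, it is a submodule. The entrances generate $G_C$, so it is the whole group.

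For large $k$, at least $\Delta$ walks of length $k+1$ start at any given vertex and end with any given third extra edge. The free choices of $y(p)$ then add to $Y$ an arbitrary $Y'$ with entries in $[0,\Delta)$. So every extension occurs.

*Proof of* (ii). Take $k=0$, so that $J$ is the matrix (6.1). The change of basis is the step from $\widehat B$ to $J$ given by
$$R=\begin{pmatrix}I&0\\I&I\end{pmatrix},\qquad S=\begin{pmatrix}A-Y&Y\\-C&C\end{pmatrix}.$$
Compare it with $(I,A\oplus0)$. A closed walk of length at most $2M$ in the graph of 3.1(c) projects to a closed walk of $A$ of length at most $M$. The matrices $Y$ and $C$ are supported on $C'$. By $(*)$, the walk meets none of their nonzero entries, and so it never enters the second block. Therefore $\operatorname{sgc}(R,S)=\operatorname{sgc}(I,A\oplus0)=0$.

Let $h$ be the composite $G_B\to G_{\widehat B}\to G_J\to G_A$. It is induced by the nonnegative map $[w,z]\mapsto w$, so it is positive. Its three factors contribute an element of $H(A)$, zero, and (by Lemma 3.2) $\nu(C)$. □

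REALIZATION THEOREM 6.2. *Let $A$ be primitive. For every $\omega\in F(A)$ there are a primitive $B$ and a positive isomorphism $h:G_B\to G_A$ with $\Omega(h)=\omega$. Hence $B\mapsto\operatorname{rsgc}[B,A]$ is onto $F(A)/K(A)$, and the shift equivalence class of $A$ holds at least $\kappa(A)$ conjugacy classes of mixing SFTs.*

*Proof.* Lemmas 5.1 and 6.1(ii) give the class of any $e_m$. The resulting $B$ has the same orbit counts as $A$, so the construction can be repeated. Every element of $F(A)$ is a sum of classes of the $e_m$. □

The construction also controls powers. The groups $G_A$ and $G_{A^k}$ are the same, so an isomorphism $h:G_B\to G_A$ is also an isomorphism $h^{(k)}:G_{B^k}\to G_{A^k}$.

LEMMA 6.3. *Let $A$ be primitive, let $p\le M$ be an odd prime, and let $k_0\ge1$. There are a primitive $B$ and a positive isomorphism $h:G_B\to G_A$ with*
$$\operatorname{sgc}(h^{(k)})\in k^{-1}e_p+H(A^k)\qquad(k\le k_0).$$
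*Here $k^{-1}$ is the inverse modulo $p$, and is read as $0$ when $p\mid k$.*

*Proof.* A step $(R,S)$ gives a step $(R,S(RS)^{k-1})$ between the $k$th powers of its ends, inducing the same map. Let $\operatorname{sgc}^{(k)}(R,S)$ be the value of the latter step. Its sum along a path inducing $h$ is $\operatorname{sgc}(h^{(k)})$. It vanishes when $R=I$, and it lies in $H(A^k)$ on nonnegative steps at $A$. It satisfies 3.1(a) and (b), and it satisfies (c) with $2kM$ in place of $2M$.

These are the only properties of $\operatorname{sgc}$ used in 3.2, 5.1 and 6.1(ii), apart from the evaluation of the rotation in (5.1). So perform the surgery with $m=p$ and $N>k_0M$. Modulo $H(A^k)$, the value $\operatorname{sgc}(h^{(k)})$ is then the sign-gyration number of $\sigma$ on one orbit of length $p$, regarded as an automorphism of $\sigma^k$. If $p\nmid k$, this is a rotation by $k^{-1}$. If $p\mid k$, it is an even permutation of fixed points, with value zero. □

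## 7. Automorphisms of the dimension module

It remains to control $K(A)$. If the entropy is allowed to grow, multiplication by a scalar is enough.

SCALING LEMMA 7.1. *Let $C$ be primitive, with $\operatorname{tr}C^m>0$ for all $m>M$, and put $A=L^2C$. Then*
$$K(A)=0,\qquad F(A)=\prod_{m:\ \operatorname{tr}C^m=0}\mathbb Z/m .$$

*Proof.* Every edge of $A$ has a parallel edge. Given a closed walk of length $m$, use edge number 2 at one place and edge number 1 elsewhere. This gives a point of least period $m$. So $m$ is missing exactly when $\operatorname{tr}C^m=0$. Multiples of periods are then periods, so $H(A)$ is generated by the $e_m$ with $m$ not missing. This gives $F(A)$.

We show that $\operatorname{sgc}(u)=0$ for every automorphism $u$. For this we may divide by the eventual kernel, so that $C$ is a nonsingular integral matrix. By 3.1(a), $\operatorname{sgc}(x)=\operatorname{sgc}(A,I)=0$, so we may assume $u$ is integral. In (3.1) take
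$$\Lambda_i=\mathbb Z^nu+\mathbb Z^n(LC)^i.$$
These lattices reach $\mathbb Z^nu$, because $(LC)^{2j}=C^jA^j$. Also $\Lambda_iA=L\,\Lambda_i(LC)\subset L\Lambda_{i+1}$. So every $S_i$ is divisible by $L$, and every step has value zero. □

SUBGROUP THEOREM 7.2. *Let $\lambda>1$ be a Perron number, and let $q_1,\dots,q_M$ be nonnegative integers. Let $F$ be the quotient of $E$ which they define as in Section 4, and let $K$ be any subgroup of $F$. There is a primitive $A$ with $K(A)=K$ and*
$$\lambda_A=\lambda,\qquad q_m(A)=q_m\ \ (m\le M),\qquad q_m(A)>0\ \ (m>M).\tag{7.1}$$

*Proof.* We will use the following observation. If $p(0)=f(0)=1$, then $p+ct^N$ is squarefree and prime to $f$ for all but at most $\deg p+\deg f$ values of $c$. Indeed, a multiple root is a root of the nonzero polynomial $Np-tp'$, and each root determines $c$. Note also that Lemma 6.1(i), with $N>M$, preserves (7.1).

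*Step 1: the orbit counts.* Write $p_\lambda=\prod_i(1-\lambda_it)=\prod_m(1-t^m)^{\alpha_m}$, where the $\lambda_i$ are the conjugates of $\lambda$. Choose $M'\ge M$ with $\alpha_m\ge\lambda^m/(2m)$ for $m>M'$. Put $q_m=1$ for $M<m\le M'$, and let
$$\eta_\infty=\prod_{m\le M'}(1-t^m)^{q_m-\alpha_m}.$$
Form $\eta$ by truncating this series below degree $N$ and adding $ct^N$, where $c=O(N)$ is an integer chosen to make $p_\lambda\eta$ squarefree.

Fix $\rho$ with $1/\lambda<\rho<1$. As $N\to\infty$, $\eta/\eta_\infty\to1$ uniformly on $|t|\le\rho$. So for large $N$ the polynomial $\eta$ has no root in this disc, and $|\log(\eta/\eta_\infty)|\le1$ there. Write $\eta/\eta_\infty=\prod_{m\ge N}(1-t^m)^{c_m}$. Cauchy's estimate and Möbius inversion give $|c_m|\le m\rho^{-m}$, which is less than $\alpha_m$ once $N$ is large. By result 4 there is a primitive $A_0$ with $\det(I-tA_0)=p_\lambda\eta$. It satisfies (7.1).

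*Step 2: supplying $K$.* Choose $\omega_1,\dots,\omega_s\in E$ whose classes generate $K$. Take each $\omega_i$ in turn, and write it as $\sum w_me_m$ with $w_m\ge0$ and $w_1=1$. Put
$$u_0=\prod_{m\le M}(1-t^m)^{w_m},\qquad u=u_0+\ell_it^N,$$
where $\ell_i\nmid L$ is a prime different from the earlier ones. Let $v$ be the truncation of $1/u_0$ below degree $N$, plus $ct^N$. We can take $\ell_i$ from a list independent of $N$, and $c=O(N)$, so that $uv$ is squarefree and prime to $\det(I-tA')$, where $A'$ is the matrix constructed so far. The matrices
$$W=\begin{pmatrix}v(2-uv)&uv-1\\1-uv&u\end{pmatrix}\begin{pmatrix}u&0\\0&v\end{pmatrix}$$
form a thin family. The left factor has determinant 1, so the module of $W^\sharp$ is $\mathcal R/(u(1/x))\oplus\mathcal R/(v(1/x))$. Apply Lemma 6.1(i) with the split extension.

After $s$ rounds we have a primitive $A_1$ satisfying (7.1), with $\det(I-tA_1)$ squarefree and with module
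$$G_1=V_0\oplus V_1\oplus\dots\oplus V_s.$$
For $i\ge1$, $V_i$ is the ring $\mathcal R/(u(1/x))$ of round $i$. The module $V_0$ collects the other summands, and it carries the eigenvalue $\lambda$. For $i\ge1$ we have $\operatorname{sgc}(x|V_i)=\omega_i$, by 3.1(d). Since $u(1)=\ell_i$, there is a ring homomorphism $\chi_i:V_i\to\mathbb Z/\ell_i$ with $x\mapsto1$.

*Step 3: detecting automorphisms by congruences.* We have $\operatorname{Aut}(G_1)=\prod\Gamma_i$, where $\Gamma_i=\operatorname{Aut}(V_i)$. The characteristic polynomial of $V_i$ is squarefree, so we may identify $V_i\otimes\mathbb Q$ with a product of number fields. For a suitable integer $\Delta$, $V_i[1/\Delta]$ is the product of their rings of $\Delta$-integers. Thus $\Gamma_i$ is a subgroup of the finitely generated group $\mathcal U_i$ of $\Delta$-units. A prime $\mathfrak l$ of degree one in one of these fields, lying over $\ell\nmid\Delta$, gives a surjection $\chi_{\mathfrak l}:V_i\to\mathbb Z/\ell$. An element $\gamma\in\Gamma_i$ acts on the target as $\gamma\bmod\mathfrak l$.

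Choose $b$ so that $L^b$ kills every element of each $\mathcal U_i/\Gamma_i$ which is killed by a power of $L$. Suppose $\gamma\in\Gamma_i$ equals $\beta^{L^{b+1}}$ in the product of fields. Then $\beta\in\mathcal U_i$ and $\beta^{L^b}\in\Gamma_i$, so $\gamma\in\Gamma_i^L$.

Put $L_*=L^{b+2}$. By result 5, each $\gamma\notin\Gamma_i^L$ fails to be an $L_*$th power modulo infinitely many primes of degree one. The group $\Gamma_i/\Gamma_i^{L_*}$ is finite. So there is a nonempty finite set $\mathcal L_i$ of such primes, lying over distinct rational primes which do not divide $\Delta L\ell_1\cdots\ell_s$, such that for $\gamma\in\Gamma_i$,
$$\gamma\text{ is an }L_*\text{th power modulo every }\mathfrak l\in\mathcal L_i\quad\Longrightarrow\quad\gamma\in\Gamma_i^L.\tag{7.2}$$

For $i\ge1$, let $\psi_i:G_1\to\mathbb Z/Q_i$ combine $\chi_i$ with the $\chi_{\mathfrak l}$ for $\mathfrak l\in\mathcal L_i$. Let $\psi_0:G_1\to\mathbb Z/Q_0$ combine all of $\chi_1,\dots,\chi_s$ with the $\chi_{\mathfrak l}$ for $\mathfrak l\in\mathcal L_0$. Each $Q_i$ is squarefree and prime to $L$, and each $\psi_i$ is onto. An automorphism $\gamma$ of $G_1$ acts on $\mathbb Z/Q_i$ as a unit, which we write $\psi_i(\gamma)$. Put $a_i=\psi_i(x)$.

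*Step 4: a ring whose units have few residues.* Write $Q,a$ for $Q_i,a_i$. Put $n=Q^j$ and $N=\ell^j$, where $\ell$ is the least prime factor of $Q$. In $(x-a)^n$, the coefficients of $x^{n-1},\dots,x^{n-N+1}$ vanish modulo $Q$. Choose a monic $g\equiv(x-a)^n\pmod Q$ whose intermediate coefficients lie in $[0,Q)$, and whose constant term is $-\pi$ for a prime $\pi\equiv a^n\pmod Q$. By Dirichlet's theorem, $\pi$ can be taken from a finite list independent of $j$, in such a way that $g$ is prime to any given nonzero polynomial. As $j\to\infty$, the $1\times1$ matrices $(t^ng(1/t))^L$ form a thin family, with module
$$\mathcal O=\mathcal R/(g^L).$$

Let $u$ be a unit of $\mathcal O$. It acts in the same way on each of the $L$ quotients $g^r\mathcal O/g^{r+1}\mathcal O\cong\mathcal R/(g)$. Since $LE=0$, Lemma 3.3 gives
$$\operatorname{sgc}(u)=0.\tag{7.3}$$
The norm of $u$ from $\mathbb Z[1/\pi][x]/(g)$ to $\mathbb Z[1/\pi]$ is a unit $\epsilon\pi^k$, with $\epsilon=\pm1$. Modulo $Q$ this norm is $u(a)^n$. As $n$ is odd, we get $(\epsilon\,u(a)a^{-k})^n=1$ in $\mathbb Z/Q$. Hence
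$$u(a)=\epsilon\,a^k\zeta,\qquad\text{where }\zeta\text{ has order prime to }L.\tag{7.4}$$
Finally, the element $(x-a)^{nL-1}$ generates a copy of $\mathbb Z/Q$ in $\mathcal O/Q\mathcal O$, on which $x$ acts as $a$. Let $\theta:\mathbb Z/Q\to\mathcal O/Q\mathcal O$ be this embedding.

*Step 5: gluing.* Let
$$G=\{(v,z_0,\dots,z_s)\in G_1\oplus\mathcal O_0\oplus\dots\oplus\mathcal O_s:\ z_i\bmod Q_i=\theta_i(\psi_i(v))\text{ for all }i\}.$$
This module is built from $G_1$ by successive extensions with kernels $Q_i\mathcal O_i\cong\mathcal O_i$. Choose the $g_i$ in turn, each with $j$ large and each prime to the characteristic polynomial constructed so far. By Lemma 6.1(i), $G\cong G_A$ for a primitive $A$ satisfying (7.1).

The summands of $G\otimes\mathbb Q$ have coprime characteristic polynomials. An automorphism of $G$ therefore preserves them, along with the quotient $G_1$ and the submodules $Q_i\mathcal O_i$. So the automorphisms of $G$ are exactly the tuples $(\gamma,u_0,\dots,u_s)$ with
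$$\gamma=(\gamma_0,\dots,\gamma_s)\in\textstyle\prod\Gamma_i,\qquad u_i\in\mathcal O_i^\times,\qquad \psi_i(\gamma)=u_i(a_i).$$
By Lemma 3.3 and (7.3), such a tuple has $\operatorname{sgc}$ equal to $\sum_i\operatorname{sgc}(\gamma_i)$.

Write $u_i(a_i)=\epsilon_ia_i^{k_i}\zeta_i$ as in (7.4). Each $\zeta_i$ is an $L_*$th power, so (7.2) gives
$$\gamma_i=\epsilon_i\,x^{k_i}\beta_i^L,\qquad\beta_i\in\Gamma_i.$$
For $i\ge1$, both $\psi_0$ and $\psi_i$ include $\chi_i$, where $x$ acts as 1. Hence $\epsilon_0\zeta_0\equiv\epsilon_i\zeta_i\pmod{\ell_i}$. The $\zeta$'s have odd order and $\ell_i$ is odd, so $\epsilon_i=\epsilon_0$.

The automorphism multiplies the Perron functional by $\epsilon_0\lambda^{k_0}$ times an even power of a nonzero real number. If it is positive, then every $\epsilon_i$ is 1, and its $\operatorname{sgc}$ is
$$k_0\operatorname{sgc}(x|G_1)+\sum_{i\ge1}(k_i-k_0)\,\omega_i .$$
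The first term lies in $H(A_1)=H(A)$. Thus $K(A)\subset K$.

Conversely, fix $i\ge1$. Take $\gamma_i=x$ and $u_i=x$, and take all other components to be 1. This tuple satisfies the conditions, because $\chi_i(x)=1$. It is positive and has $\operatorname{sgc}$ equal to $\omega_i$. So $K(A)=K$. □

## 8. The counterexamples

THEOREM 8.1. *Fix a Perron number $\lambda>1$ and nonnegative integers $q_1,\dots,q_M$, with group $F$. The values of $\kappa$ on the primitive matrices satisfying* (7.1) *are precisely the divisors of $|F|$. In particular, some $|F|$ of these matrices are shift equivalent and define pairwise nonconjugate shifts.*

*For every $N\ge2$ there are $N$ shift equivalent, pairwise nonconjugate mixing SFTs of entropy $\log\lambda$ whose only missing period is $N$.*

*Proof.* A finite abelian group has subgroups of every index dividing its order, so the first part follows from Theorems 7.2 and 6.2. For the second, take $M=N$, with $q_N=0$ and $q_m=1$ for $m<N$. Then $F=\mathbb Z/N$. □

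THEOREM 8.2. *The matrix*
$$A=\begin{pmatrix}0&1&0\\0&0&1\\1&1&0\end{pmatrix}$$
*has $\kappa(A)=24$. Its shift equivalence class therefore holds at least 24 conjugacy classes.*

*Proof.* The points of $\sigma_A$ are the concatenations of a loop $a$ of length 2 and a loop $b$ of length 3. So $(q_1,\dots,q_6)=(0,1,1,0,1,0)$, and the words $a^ib^j$ with $i,j\ge1$ give every least period from 7 on. Hence $F(A)=\mathbb Z/4\times\mathbb Z/6$.

The module is $\mathbb Z[\lambda]$, where $\lambda^3=\lambda+1$. This is the ring of integers of the cubic field of discriminant $-23$, whose units are well known to be $\pm\lambda^k$. So the positive automorphisms are the powers of $x$, which come from the shift. Thus $K(A)=0$. □

THEOREM 8.3. *Let $\kappa_n$ be the maximum of $\kappa(A)$ over primitive $n\times n$ matrices. Then*
$$\log\kappa_n=n^2\log n-\tfrac34n^2+O(n\log n).$$

*Proof.* Let $n\ge3$. For the lower bound, let $C$ be Wielandt's matrix: the cycle $1\to2\to\dots\to n\to1$ with one more edge $n\to2$. The lengths of its closed walks fill the intervals $[j(n-1),jn]$. So for $1\le j\le n-2$, the $n-j-1$ integers strictly between $(j-1)n$ and $j(n-1)$ are omitted. By Lemma 7.1,
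$$\log\kappa(L^2C)=\sum_{j=1}^n(n-j)\log(jn)+O(n\log n),$$
and this has the stated size.

For the upper bound, let $A$ be any primitive $n\times n$ matrix. We bound the product of its missing periods, which is at least $\kappa(A)$. Let $c$ be a shortest cycle, of length $s\le n$, based at a vertex $v$. Suppose $w$ is a closed walk at $v$ which is not a power of $c$. Factor $w$ into first-return loops, move all copies of $c$ to the front, and add $i\ge1$ more copies. The result has just one run of $c$'s cyclically, so it is not a proper power. Hence no period $|w|+is$ with $i\ge1$ is missing.

There is such a $w$ of length less than $2n$. Using $w^s$, we see that the missing multiples of $s$ are less than $2ns$. They contribute $O(n\log n)$ to the logarithm.

For the other residues, consider the graph on the pairs (vertex, length modulo $s$). It is strongly connected. For $1\le j<s$, at least $jn+1$ pairs can be reached from $(v,0)$ within $jn$ edges, and $j+1$ of them lie over one vertex. Returning from that vertex to $v$, we get closed walks of length less than $(j+1)n$ in at least $j$ nonzero residue classes. So the nonzero classes can be numbered in such a way that the missing periods in the $j$th class are less than $(j+1)n$.

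The sum of $\log m$ over the $m\le T$ in one residue class is at most $\log T+\frac1s\int_1^T\log y\,dy$. Therefore
$$\log\kappa(A)\le\frac1s\sum_{j=1}^s jn\,(\log(jn)-1)+O(n\log n).$$
The main term is the average of an increasing sequence, so it is largest when $s=n$. There it equals $n^2\log n-\frac34n^2+O(n\log n)$. □

Given shift equivalent SFTs numbered $1,\dots,r$, write $i\sim_kj$ when the $k$th powers of the $i$th and $j$th are conjugate. Then:

(α) $i\sim_kj$ implies $i\sim_{kl}j$ for all $l\ge1$;

(β) there is $D\ge1$ such that $\sim_k$ has a single class for all $k>D$ [18].

THEOREM 8.4. *Let $\sim_1,\sim_2,\dots$ be any equivalence relations on $\{1,\dots,r\}$ which satisfy* (α) *and* (β). *There are shift equivalent primitive matrices $B_1,\dots,B_r$ such that, for all $i,j,k$,*
$$\operatorname{rsgc}[B_i^k,B_j^k]=0\iff i\sim_kj.$$
*In particular, $\sigma_{B_i}^k$ and $\sigma_{B_j}^k$ are not conjugate when $i\not\sim_kj$.*

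*Proof.* Choose distinct odd primes $p_1,\dots,p_D$ larger than $D$ and $r$. Let $\mathcal D$ be the set of all divisors of the numbers $dp_d$, and put $M=\max\mathcal D$.

Build a graph from a base vertex with loops of lengths $M+1,\dots,2M+1$. For each $m\le M$ outside $\mathcal D$, add an $m$-cycle, joined to and from the base vertex by new paths of length $M$. The matrix $C$ of this graph is primitive, and $\operatorname{tr}C^m=0$ exactly when $m\in\mathcal D$. Put $A=L^2C$. Lemma 7.1, applied to $L^{2k-2}C^k$, gives
$$K(A^k)=0,\qquad F(A^k)=\prod_{m:\ mk\in\mathcal D}\mathbb Z/m .$$
This group is zero for $k>M$. It has the factor $\mathbb Z/p_d$ exactly when $k\mid d$.

Let $n_d(i)$ be the least member of the $\sim_d$ class of $i$. Starting from $A$, apply Lemma 6.3 with $k_0=M$, using each prime $p_d$ exactly $n_d(i)$ times. This gives $B_i$ and a positive $h_i:G_{B_i}\to G_A$ such that, for all $k$,
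$$\Omega(h_i^{(k)})=\sum_{d\le D,\ k\mid d}k^{-1}n_d(i)\,e_{p_d}.$$
Since $p_d>r$, the values for $i$ and $j$ agree exactly when $i\sim_dj$ for every multiple $d\le D$ of $k$. By (α) and (β), this says that $i\sim_kj$. □

## 9. Remarks

1. Granting (C), the results become exact. By Theorem 6.2, the conjugacy classes in the shift equivalence class of $A$ correspond bijectively to $F(A)/K(A)$. At each entropy, the numbers of classes which occur with given short orbit counts are then precisely the divisors of $|F|$, and every positive integer occurs. The matrix of Theorem 8.2 has exactly 24 classes. Its size is the least possible, since a smaller primitive matrix has no missing period. Theorem 8.3 gives the growth of the largest number of classes in size $n$. By Theorem 8.4, (α) and (β) are the only constraints on conjugacy of powers.

2. The method of [9] is to find one isomorphism with nonzero $\operatorname{sgc}_2$, and then to test the fundamental units of a number field. Here the isomorphism is supplied for every $A$ by surgery, and the units are controlled by scaling or by gluing. We do not know whether the parts of [6] which we have not seen overlap with Theorem 6.2 or its consequences.

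3. Several devices come from earlier work. The congruence in Lemma 3.1(a) is due, with a different modulus, to Kim, Roush and Wagoner [10]. Embedding a small shift in a large one, and representing a signed matrix by a double cover, are techniques of Boyle and Handelman [2], [3]. Truncated power series are used to build matrices in [7]. The matrix $Z_N$ is a commutator of lifts of commuting matrices, as in Milnor's construction of symbols in $K_2$ [13]; its relevance here is suggested by [17]. Step 3 of Theorem 7.2 follows Chevalley's congruence theorem for units [5].

4. Automorphisms of $\sigma_A$ induce positive automorphisms of $G_A$ with $\Omega=0$. So the image of the dimension representation has index at least $|K(A)|$ among the positive automorphisms. By Theorem 7.2 this index is unbounded at every entropy. The first example in which it exceeds 1 is in [10].

5. Surgery enlarges matrices. Theorems 8.2 and 8.3 bound the size of one member of the class only, so Theorem 8.2 is consistent with the result of [6] on pairs of $3\times3$ matrices. We have not determined how many shift equivalent, pairwise nonconjugate primitive matrices can all have size $n$.

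## References

[1] E. Artin and J. Tate, *Class Field Theory*, Benjamin, New York, 1968.

[2] M. Boyle and D. Handelman, The spectra of nonnegative matrices via symbolic dynamics, Ann. of Math. **133** (1991), 249–316.

[3] ———, Algebraic shift equivalence and primitive matrices, Trans. AMS **336** (1993), 121–149.

[4] M. Boyle and W. Krieger, Periodic points and automorphisms of the shift, Trans. AMS **302** (1987), 125–149.

[5] C. Chevalley, Deux théorèmes d'arithmétique, J. Math. Soc. Japan **3** (1951), 36–44.

[6] *Conjugacy for mixing subshifts of finite type is decidable*, preprint, arXiv:2612.45226.

[7] K. H. Kim, N. S. Ormes, and F. W. Roush, The spectra of nonnegative integer matrices via formal power series, JAMS **13** (2000), 773–806.

[8] K. H. Kim and F. W. Roush, Williams's conjecture is false for reducible subshifts, JAMS **5** (1992), 213–215.

[9] ———, The Williams Conjecture is false for irreducible subshifts, Ann. of Math. **149** (1999), 545–558.

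[10] K. H. Kim, F. W. Roush, and J. B. Wagoner, Automorphisms of the dimension group and gyration numbers, JAMS **5** (1992), 191–212.

[11] W. Krieger, On the subsystems of topological Markov chains, Ergodic Theory Dynam. Systems **2** (1982), 195–202.

[12] D. Lind and B. Marcus, *An Introduction to Symbolic Dynamics and Coding*, Cambridge University Press, Cambridge, 1995.

[13] J. Milnor, *Introduction to Algebraic K-Theory*, Ann. of Math. Studies **72**, Princeton University Press, Princeton, 1971.

[14] M. Nasu, Topological conjugacy for sofic systems and extensions of automorphisms of finite subsystems of topological Markov shifts, Lecture Notes in Math. **1342** (1988), 564–607.

[15] J. B. Wagoner, Triangle identities and symmetries of a subshift of finite type, Pacific J. Math. **144** (1990), 181–205.

[16] ———, Higher-dimensional shift equivalence and strong shift equivalence are the same over the integers, Proc. AMS **109** (1990), 527–536.

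[17] ———, Strong shift equivalence and $K_2$ of the dual numbers, with an appendix by K. H. Kim and F. W. Roush, J. reine angew. Math. **521** (2000), 119–160.

[18] R. F. Williams, Classification of subshifts of finite type, Ann. of Math. **98** (1973), 120–153; Errata, ibid. **99** (1974), 380–381.
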